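\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Monotonicity and sharp Strichartz inequalities]{Heat-flow monotonicity and sharp Strichartz inequalities in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the deficit in the sharp Strichartz inequality for the Schr\"odinger equation decreases under heat flow once the time exponent exceeds a constant independent of the dimension. In this range gaussians are the only extremisers.
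\end{abstract}
\maketitle

\section{Introduction}
An appealing way to understand a sharp inequality is to find a flow along which its deficit decreases. We consider this question for the Strichartz estimates
\begin{equation}\label{str}
\|e^{is\Delta}f\|_{L^p_sL^q_x(\R\times\R^d)}\le C_{p,q}\|f\|_{L^2(\R^d)};\qquad \frac2p+\frac dq=\frac d2,\quad 2\le p<\infty,\quad 2<q<\infty,
\end{equation}
where $C_{p,q}$ is the best constant; we call such triples $(p,q,d)$ admissible. Bennett, Bez and Iliopoulou \cite{BBI} proved that
\begin{equation}\label{def}
t\mapsto C_{p,q}^p\|e^{t\Delta}f\|_2^p-\|e^{is\Delta}e^{t\Delta}f\|_{L^p_sL^q_x}^p
\end{equation}
is completely monotone for $(p,q,d)=(6,6,1),(8,4,1),(4,4,2)$. For other exponents they obtained monotonicity only after enlarging the constant. The same three triples are those for which gaussians were shown to extremise \eqref{str}, by Foschi \cite{Fo}, Hundertmark--Zharnitsky \cite{HZ} and Carneiro \cite{Ca}, and through a quadratic flow in \cite{BBCH}. All of these arguments multiply out an even power.

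Gaussians were conjectured to be extremal for $p=q$ in \cite{HZ}, and for all exponents in \cite{Go}. They are local extremisers when $p=q$ \cite{GN}. Recently Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO} extended this local result to a large range of mixed norms, and showed that it fails for large $q$ when $d\le4$. The global question was left open in the remaining range.

Here we remove the arithmetic restriction while keeping the sharp constant. We find an absolute constant $p_0$ such that, in every dimension and for every real $p\ge p_0$, the quantity \eqref{def} is nonincreasing and gaussians are the only extremisers of \eqref{str}. Since $0<1/p\le1/2$, this covers a fixed proportion of the admissible segment, however large $d$ is. We also show that \emph{complete} monotonicity never holds outside the three cases of \cite{BBI}.

Some restriction on $p$ is needed: by \cite{GNO} gaussians are not extremal when $d=1$ and $p<5$, so $p_0\ge5$. We do not compute $p_0$, and in particular we do not reach the conjecture for $p=q$ and $d\ge3$.

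\emph{Organisation.} Section \ref{s2} contains the statements and some preliminaries. In Section \ref{s3} we use a flow to describe near-extremisers of the Hausdorff--Young inequality. In Section \ref{s4} we combine this with a kinetic transport estimate to show that near-extremisers of \eqref{str} are close to gaussians. Section \ref{s5} treats functions close to gaussians and completes the main proofs. Section \ref{s6} concerns complete monotonicity.

\section{Monotonicity and sharp Strichartz inequalities for general exponents}\label{s2}
Let $\G$ consist of the functions $Ce^{-z|x|^2+b\cdot x}$ with $C\in\mathbb C$, $\Re z>0$ and $b\in\mathbb C^d$. For nonzero $f\in\G$ the ratio of the two norms in \eqref{str} equals $G$, where
\[
G^p=\tfrac12\,(2/q)^{2/(q-2)}.
\]

\begin{theorem}\label{t1}
There is an absolute constant $p_0$ with the following property. Let $d\ge1$, let $(p,q,d)$ be admissible with $p\ge p_0$, and let $f\in L^2(\R^d)$ be nonzero. Then the function $Q:(0,\infty)\to\R$ given by
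\[
Q(t)=G^p\|e^{t\Delta}f\|_2^p-\|e^{is\Delta}e^{t\Delta}f\|_{L^p_sL^q_x}^p
\]
satisfies
\[
-Q'(t)\ge\frac p2\,\frac{\|\nabla e^{t\Delta}f\|_2^2}{\|e^{t\Delta}f\|_2^2}\,Q(t)\ge0 .
\]
It is strictly decreasing unless $f\in\G$.
\end{theorem}

The underlying inequality holds in the following stable form. Distances are always taken in $L^2$.

\begin{theorem}\label{t2}
For $(p,q,d)$ as in Theorem \ref{t1} we have $C_{p,q}=G$. Moreover there is an absolute constant $c_0>0$ such that
\[
G^p\|f\|_2^p-\|e^{is\Delta}f\|_{L^p_sL^q_x}^p\ge\frac{c_0}d\,\|f\|_2^{p-2}\dist(f,\G)^2 .
\]
\end{theorem}

Contrary to the usual order, we shall prove Theorem \ref{t2} first and use it to obtain the monotonicity. The next result explains why Theorem \ref{t1} concerns only the first derivative.

\begin{theorem}\label{t3}
Let $(p,q,d)$ be admissible. There is a constant $A$ for which $A\|e^{t\Delta}f\|_2^p-\|e^{is\Delta}e^{t\Delta}f\|^p_{L^p_sL^q_x}$ is completely monotone for every $f\in L^2$ if and only if $(p,q,d)\in\{(6,6,1),(8,4,1),(4,4,2)\}$.
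\end{theorem}

\subsection{Conventions}
All implicit constants are absolute. We often argue along a sequence in which the functions, the exponents \emph{and the dimension} vary; $o(1)$ refers to this sequence, and statements are meant for its late terms.

Replacing $f$ by its seventh tensor power and $(p,q,d)$ by $(p/7,q,7d)$ leaves $Q$ unchanged. It does not decrease the distance of a unit vector to $\G$, since elements of $\G$ are tensor products. In proving Theorems \ref{t1} and \ref{t2} we may therefore assume that $d\ge7$.

Let $g=(2\pi)^{-d/4}e^{-|x|^2/4}$, and let $\E$ denote integration against $\mathrm d\gamma=g^2\dd x$. Let $N=-\Delta+x\cdot\nabla=\sum n\Pi_n$, where $\Pi_n$ projects onto the Hermite polynomials of degree $n$. Norms of $f,u,\phi$ refer to Lebesgue measure, and norms of $F,R,h,k$ refer to $\gamma$ unless stated otherwise. We use Nelson's estimate $\|k\|_r\le(r-1)^{n/2}\|k\|_2$ for $r\ge2$ and polynomials of degree at most $n$ \cite{Ne}.

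For $f=gF$ put $F_\theta=e^{-i\theta N}F$ and $u_\theta=gF_\theta$, and let $\mathrm d\theta$ be normalised measure on $[0,2\pi]$. Write
\[
\ep=q-2=\frac{4q}{pd},\qquad V=(q/2)^{d/2}e^{-\ep|x|^2/4},
\]
so that $\E V=1$. The lens transform (see \cite{Go,GNO}) gives
\[
\M(F):=G^{-1}\|e^{is\Delta}f\|_{L^p_sL^q_x}=\Big(\int(\E V|F_\theta|^q)^{p/q}\dd\theta\Big)^{1/p}.
\]
The \emph{symmetries} are generated by translations, modulations, constant phases and the metaplectic action of $SL_2(\R)$. The last contains the dilations, the maps $e^{is\Delta}$ and the maps $f\mapsto u_\theta$. They preserve $\M$ and act transitively on the unit vectors of $\G$.

\begin{lemma}\label{l:el}
\emph{(a)} Let $[z]=\max(1,|z|)$ and $|\sigma|\le\frac12$. For $z\in\mathbb C$,
\[
|1+z|^{2+\sigma}=1+(2+\sigma)\Re z+|z|^2[z]^\sigma(1+\sigma\vartheta),
\]
where $|\vartheta|\lesssim1$ and $\vartheta|z|^2=\frac12|z|^2+(\Re z)^2+O((|z|+|\sigma|)|z|^2)$.

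\emph{(b)} If $\ell\ge0$, $\E e^\ell\le2$, $0<\ep\le\frac1{100}$ and $k$ has degree at most $1/\ep$, then $\E\,\ell^2e^{\ep\ell}|k|^2\lesssim\|(N+1)k\|_2^2$.
\end{lemma}
\begin{proof}
For $|z|\le\frac12$, (a) is Taylor's theorem, the third derivatives being $O(|\sigma|)$. For $|z|>\frac12$, the function $[z]^{-\sigma}(|1+z|^{2+\sigma}-1-(2+\sigma)\Re z)$ equals $|z|^2$ at $\sigma=0$ and has $\sigma$-derivative $O(|z|^2)$.

For (b), $\gamma(\ell>s)\le2e^{-s}$ and Nelson's estimate with $r=4$ give
\[
\E\,1_{\ell>s}|k|^2\le4e^{-s/5}\|k\|_2^2+2\|\Pi_{>s/4}k\|_2^2 .
\]
Now integrate against $\mathrm d(s^2e^{\ep s})$.
\end{proof}

\section{Monotonicity and the Hausdorff--Young inequality}\label{s3}
For $r>2$ let $\B_r(\phi)$ be $\|\widehat\phi\|_r/\|\phi\|_{r'}$ divided by its value at $g$. Beckner's theorem \cite{Be} states that $\B_r\le1$. Equivalently, $T=(-i\sqrt{r'-1})^N$ is a contraction from $L^{r'}(\gamma)$ to $L^r(\gamma)$; indeed $\B_r(g^{2/r'}F)=\|TF\|_r/\|F\|_{r'}$.

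Let $\G_+$ consist of the functions $Ce^{-Ax\cdot x+b\cdot x}$ with $A$ real and positive definite and $C,b$ complex. Let $\phi^\sharp$ be $|\phi|^{r'/2-1}\phi$ normalised in $L^2$. We need a qualitative version of Christ's stability theorem \cite{ChHY} that is uniform in the dimension, and we include a proof.

\begin{proposition}\label{p:HY}
If $r\to2$ and $\B_r(\phi)=1-o(r-2)$, then $\dist(\phi^\sharp,\G_+)\to0$.
\end{proposition}

The flow below is in the spirit of \cite{Be,Ja,IV}. The device of stopping a flow at a prescribed distance from the extremisers comes from \cite{ChRS,DEFFL}.

\begin{proof}
In this proof $\ep=r-2$ and $\ep'=2-r'$. Suppose the distance stays bounded below. Choose $\eta\to0$ so slowly that $\ep=o(\eta^2)$ and $1-\B_r(\phi)=o(\ep\eta^2)$.

\emph{Step 1: reduction to distance $\eta$.} By density we may take $\phi=g^{2/r'}F$ with $F$ a polynomial. Let $B_s$ be Brownian motion, and define polynomials $F^s$ for $0\le s\le1$ by
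\[
TF^s(y)=TF(B_s+\sqrt{1-s}\,y).
\]
Almost surely this is a continuous path of nonzero polynomials from $F$ to a constant, and $\|TF^s\|_r^r$ is a martingale.

Let $\widetilde F(x',x)=F(\sqrt s\,x'+\sqrt{1-s}\,x)$. Since $T\otimes T$ commutes with rotations, $F^s=(T\otimes I)\widetilde F(B_s/\sqrt s,\cdot)$. By Minkowski's inequality and Beckner's theorem in $x'$, the mean of $\|F^s\|_{r'}^r$ is at most $\|\widetilde F\|_{r'}^r=\|F\|_{r'}^r$. By the Markov property $\|F^s\|_{r'}^r$ is therefore a supermartingale.

Stop when the distance first equals $\eta$. By optional stopping, some outcome has a quotient at least as large as that of $F$. So we may assume that $\dist(\phi^\sharp,\G_+)=\eta$.

\emph{Step 2: expansion.} Affine changes of variable and modulations preserve $\B_r$, so we may assume that the nearest point of $\G_+$ is a positive multiple of $g$. Then $\phi^\sharp/g$ has mean $\sqrt{1-\eta^2}$, and $\Pi_1$ and $\Re\Pi_2$ annihilate it. If $\|F\|_{r'}=1$ then $\|F-\phi^\sharp/g\|_{3/2}\lesssim\ep$. Each $\Pi_n$ with $n\le2$ is bounded from $L^{3/2}$ to $L^2$. Dividing $F$ by its mean, we arrive at $F=1+R$ with
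\[
\E R=0,\qquad\|\Pi_1R\|_2+\|\Re\Pi_2R\|_2=o(\eta),\qquad X:=\|F\|_{r'}^{r'}-1=(1+o(1))\eta^2 .
\]
Put $\widetilde R=TR$ and $Y=\|1+\widetilde R\|_r^r-1$. Since $1+Y=(1+X)^{1+\ep}\B_r(\phi)^r$, we have $Y-X=(1+o(1))\ep\eta^2$. By Lemma \ref{l:el}(a),
\begin{equation}\label{size}
\E|R|^2[R]^{-\ep'}=(1+o(1))\eta^2,\qquad \E|\widetilde R|^2[\widetilde R]^{\ep}=(1+o(1))\eta^2 .
\end{equation}
In particular $\|\widetilde R\|_r\le\|R\|_{r'}\lesssim\eta$.

Let $\kappa\to0$ and $L\to\infty$ sufficiently slowly. Put
\[
\Omega=\{|R|>\kappa\},\qquad \ell=1_\Omega(L+\log[R]),\qquad R_0=R1_{\Omega^c},
\]
and define $\widetilde\Omega,\widetilde\ell$ from $\widetilde R$ in the same way. Then $e^{r'(\ell+L1_\Omega)}$ and $e^{r(\widetilde\ell+L1_{\widetilde\Omega})}$ have means $1+o(1)$. By H\"older's inequality and Beckner's theorem there is $\lambda_1=1+o(\ep)$ such that, for all $h$,
\[
\E e^{\ep(\widetilde\ell+L1_{\widetilde\Omega})}|Th|^2\le\lambda_1\E e^{-\ep'(\ell+L1_\Omega)}|h|^2 .
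\]
The quadratic form $\K(h)=\ep^{-1}(\lambda_1\E e^{-\ep'\ell}|h|^2-\E e^{\ep\widetilde\ell}|Th|^2)$ thus satisfies
\begin{equation}\label{bad1}
\K(h)\ge\tfrac L2\big(\E1_\Omega e^{-\ep'\ell}|h|^2+\E1_{\widetilde\Omega}e^{\ep\widetilde\ell}|Th|^2\big).
\end{equation}
Apply Lemma \ref{l:el}(a) to $X$ and $Y$ again, absorbing $\vartheta$ into $L$ on $\Omega$ and $\widetilde\Omega$. This gives
\begin{align*}
\E e^{-\ep'\ell}|R|^2&\le X+\ep\big((\tfrac32+o(1))\eta^2-\|\Im R_0\|_2^2\big),\\
\E e^{\ep\widetilde\ell}|\widetilde R|^2&\ge Y-\ep(\tfrac32+o(1))\eta^2,
\end{align*}
and hence $\K(R)\le(2+o(1))\eta^2-\|\Im R_0\|_2^2$. By \eqref{size} and \eqref{bad1},
\[
\|R-R_0\|_{r'}=o(\eta),\qquad\E1_{\widetilde\Omega}e^{\ep\widetilde\ell}|\widetilde R|^2=o(\eta^2),\qquad\|R_0\|_2=(1+o(1))\eta .
\]
It follows that $\Pi_0R_0$, $\Pi_1R_0$ and $\Re\Pi_2R_0$ have norm $o(\eta)$, and so
\begin{equation}\label{up}
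\K(R)\le(2+o(1))\eta^2-\|\Pi_2R_0\|_2^2 .
\end{equation}

\emph{Step 3: a lower bound.} Let
\[
\K_0=\ep^{-1}(1-T^*T)=\ep^{-1}(1-(1+\ep)^{-N}),\qquad k=100(100+\K_0)^{-1}R_0 .
\]
Since $T^*T$ is a Markov operator, $\|k\|_\infty\le1$. Therefore $k$ and $\K_0k=100(R_0-k)$ are $O(\eta)$ in $L^r$.

Split $k=k'+k''$ at degree $1/\ep$, so that $\|(N+1)k'\|_2+\ep^{-1}\|k''\|_2\lesssim\eta$. Using Lemma \ref{l:el}(b) for $k'$ and $\K\ge0$ for $k''$, we find
\[
\E\min(\ell,\ep^{-1})^2|k|^2+\E\min(\widetilde\ell,\ep^{-1})^2e^{\ep\widetilde\ell}|Tk|^2\lesssim\eta^2 .
\]
Interpolating with the bound $1/\ep$ in $L^\infty$ also gives $\|\min(\ell,\ep^{-1})k\|_r\lesssim\eta$. Now
\[
\K(R,k)=\langle R,\K_0k\rangle-\E\frac{1-e^{-\ep'\ell}}\ep R\bar k-\E\frac{e^{\ep\widetilde\ell}-1}\ep\widetilde R\,\overline{Tk}+o(\eta^2).
\]
The two expectations are supported on $\Omega$ and $\widetilde\Omega$, so they are $o(\eta^2)$ by H\"older's inequality. For the same reason we may replace $R$ by $R_0$ in the first term. Also $\K(k)\le\langle\K_0k,k\rangle+o(\eta^2)$. Since $\K(R-k)\ge0$,
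\[
\K(R)\ge\Big\langle\frac{100\K_0}{100+\K_0}R_0,R_0\Big\rangle-o(\eta^2)\ge(2.9-o(1))\eta^2-\|\Pi_2R_0\|_2^2 .
\]
This contradicts \eqref{up}.
\end{proof}

\section{Near-extremisers and the kinetic transport equation}\label{s4}
\begin{proposition}\label{p:gl}
If $d\ge7$, $p\to\infty$, $\|f\|_2=1$ and $\M(F)\ge1-o(\ep)$, then $\dist(f,\G)\to0$.
\end{proposition}

We may take $f$ to be a Schwartz function. For $b>0$ put
\[
\varrho_b(\theta)=\sqrt{2\pi e}\,\Big(\int|u_\theta|^{2+2b/d}\dd x\Big)^{1/b}.
\]
This is $\pi$-periodic in $\theta$ and nondecreasing in $b$. When $q=2+2b/d$,
\begin{equation}\label{area}
\int\varrho_b^2\dd\theta=e(1+b/d)^{-d/b}\M(F)^p,\qquad 1\le e(1+b/d)^{-d/b}\le e^{b/(2d)} .
\end{equation}
The density $|u_\theta|^2$ is the distribution of the observable $x\cos\theta-2i\nabla\sin\theta$ in the state $f$. Consequently $SL_2(\R)$ acts linearly on the planar star body with radial function $\varrho_b$.

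The first lemma identifies the Strichartz constant to within a factor $1+O(1/d)$ at one exponent. It uses the Wigner distribution and the Hausdorff--Young inequality, a combination familiar from \cite{Li}, to pass to the kinetic transport equation. We then follow the multilinear approach of \cite{BBGL}, keeping track of constants.

\begin{lemma}\label{l:kin}
If $d\ge7$ and $\|f\|_2=1$, then $\int\varrho_{1/2}^2\dd\theta\le1+O(1/d)$.
\end{lemma}
\begin{proof}
For this proof take $q=2+\frac1{d-1}$, so that $b\ge\frac12$, $q'=2-\frac1d$, $q/q'=d'$ and $p=4q'$. By \eqref{area} it suffices to show that $\M(F)^{pd}\lesssim1$. Let
\[
W(x,v)=\int f(x+\tfrac y2)\overline{f(x-\tfrac y2)}e^{-iy\cdot v/2}\dd y .
\]
Its $L^2$ norm depends only on $d$, and replacing $f$ by $u_\theta$ rotates it in $(x,v)$. Let $w=(|W|/\|W\|_2)^{q'}$, a unit vector in $L^{(2d)'}(\R^{2d})$. Let $w_\theta$ be its push-forward under $z=(x,v)\mapsto z_\theta=x\cos\theta+v\sin\theta$.

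Beckner's theorem in $y$ gives $\|u_\theta\|_q^p\le C_d\|w_\theta\|_{d'}^2$, with equality when $f=g$. In that case
\[
\|w_\theta\|_{d'}=(1-\tfrac1{2d})^{-d/2}(1+\tfrac1{2(d-1)})^{-(d-1)/2}\ge1 .
\]
Hence $\M(F)^p\le\int\|w_\theta\|_{d'}^2\dd\theta$ in general. By duality there are probability densities $\sigma_\theta$ on $\R^d$ and a $\pi$-periodic $\psi\ge0$ with $\int\psi^2\dd\theta=1$ such that
\begin{equation}\label{multi}
\M(F)^{pd}\le\int_{\R^{2d}}\Big(\int\psi(\theta)\sigma_\theta(z_\theta)^{1/d}\dd\theta\Big)^{2d}\dd z .
\end{equation}

Multiply out the power, with angles $\theta_1,\dots,\theta_{2d}$. The geometric Brascamp--Lieb inequality \cite{BCCT} states that $\int\prod_j\sigma_{\theta_j}(z_{\theta_j})^{1/d}\dd z\le1$ if $\sum_je^{2i\theta_j}=0$. For $|\tau|<1$ let $P_\tau(\theta)=(1-|\tau|^2)|e^{2i\theta}-\tau|^{-2}$. These are the functions $|S(\cos\theta,\sin\theta)|^{-2}$ with $S\in SL_2(\R)$.

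When the $e^{2i\theta_j}$ are distinct, $\prod_jP_\tau(\theta_j)$ attains its maximum, and the corresponding $S$ takes the directions to ones with $\sum_je^{2i\theta_j}=0$. Changing variables by $S$,
\[
\int\prod_j\sigma_{\theta_j}(z_{\theta_j})^{1/d}\dd z\le\sup_\tau\prod_jP_\tau(\theta_j)^{1/2}\le(d-1)\int\prod_jP_\tau(\theta_j)^{1/2}\dd\nu(\tau).
\]
Here $\nu$ is the invariant measure, with density $\pi^{-1}(1-|\tau|^2)^{-2}$. For the last step, move the maximum to $\tau=0$ and note that the product is $(1-|\tau|^2)^d$ times a subharmonic function. Thus \eqref{multi} is at most $d\int\mathcal A^{2d}\dd\nu$, where $\mathcal A(\tau)=\int\psi P_\tau^{1/2}\dd\theta$.

The kernel $\Xi(\tau,\tau')=\int(P_\tau P_{\tau'})^{1/2}\dd\theta$ is M\"obius invariant. Comparing Taylor coefficients with those of $(1-|\tau|^2)^{-1/3}$,
\[
\Xi(\tau,0)=(1-|\tau|^2)^{1/2}\sum_n\tbinom{-1/2}n^2|\tau|^{2n}\le(1-|\tau|^2)^{1/6}.
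\]
So $\Xi(\cdot,0)\in L^7(\nu)$, and the $TT^*$ argument with Young's inequality for kernels gives $\int\mathcal A^{14}\dd\nu\lesssim1$.

We may suppose that $\mathcal A$ is largest at $0$. Since $\psi$, $P_\tau^{1/2}$ and $1$ are unit vectors,
\[
2\mathcal A(\tau)^2\le\mathcal A(\tau)^2+\mathcal A(0)^2\le1+\Xi(\tau,0)\le2-|\tau|^2/6 .
\]
Treating $|\tau|\le\frac12$ and $|\tau|>\frac12$ separately, we conclude that $\int\mathcal A^{2d}\dd\nu\lesssim1/d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gl}]
Let $b=\ep d/2\to0$ and $a=\sqrt b$. By hypothesis $\int\varrho_b^2\dd\theta\ge1-o(1/d)$. Define
\[
\omega=2\big((\varrho_{1/2}/\varrho_b)^{1/2}-1\big),\qquad\varrho=e^{-a/d}\varrho_b\,(1-\sqrt a\,\omega)_+ .
\]
Lemma \ref{l:kin} gives $\int\varrho_b^2\,\omega\dd\theta\le\frac12\int(\varrho_{1/2}^2-\varrho_b^2)\dd\theta\lesssim1/d$. Therefore
\begin{equation}\label{big}
\int\varrho^2\dd\theta\ge1-o(1/d).
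\end{equation}
The star body with radial function $\varrho$ also transforms linearly under $SL_2(\R)$. Write $D(\theta,\theta')=\varrho(\theta)\varrho(\theta')|\sin(\theta-\theta')|$.

\begin{lemma}\label{l:pair}
We have $D\le1$. If $D(\theta,\theta+\frac\pi2)\ge1-o(1/d)$, then $\dist(u_\theta,\G_+)\to0$.
\end{lemma}
\begin{proof}
By invariance it suffices to consider the pair $(0,\frac\pi2)$, and we may assume that $\omega<a^{-1/2}$ at both angles. Let $E$ denote integration against $|u_0|^2\dd x$, and put
\[
\xi=\log\big(\sqrt{2\pi e}\,|u_0|^{2/d}/\varrho_b(0)\big),\qquad\chi=\tanh(a\xi/2).
\]
Then $Ee^{b\xi}=1$ and $\omega(0)=E\Phi(\xi)$, where $\Phi(\xi)=2(e^{\xi/2}-1)-(e^{b\xi}-1)/b$.

We have $\Phi\gtrsim\xi^2e^{\xi/4}$ for $\xi\ge0$, and $\Phi\gtrsim\min(\xi^2,|\xi|,1/b)$ for $\xi\le0$. It follows that
\[
\chi^2\lesssim a\Phi(\xi),\qquad\frac{e^{b\xi}-1}b-\frac2a\chi\le Ca\Phi(\xi).
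\]
Indeed, the left side of the second inequality is at most $b\xi^2e^{b\xi}+a^2\xi^3$ for $\xi\ge0$, at most $b\xi^2/2$ for $-4/a\le\xi\le0$, and at most $0$ for $\xi\le-4/a$. Hence
\[
E\chi^2\lesssim a\,\omega(0)\le\sqrt a,\qquad E\chi\ge-Ca^2\omega(0).
\]

Define $r$ by $1-2/r=a/d$, and let $\phi=(1+\chi)u_0$. As $e^{a\xi}=(1+\chi)/(1-\chi)$, H\"older's inequality gives
\[
\|\phi\|_{r'}^2\le\|e^{a\xi}\|_{L^{d/a}(\mathrm dx)}\int e^{-a\xi}|\phi|^2\dd x=\big(\sqrt{2\pi e}/\varrho_b(0)\big)^a(1-E\chi^2).
\]
Use tildes for the same objects at the angle $\frac\pi2$. The unitary map $U:u_0\mapsto u_{\pi/2}$ is a rescaled Fourier transform fixing $g$, and
\[
\|g\|_r/\|g\|_{r'}=(2\pi e)^{-a/2}e^{O(a^3/d^2)} .
\]
Moreover,
\[
\Re\langle U\phi,\widetilde\phi\rangle\ge1-\tfrac12(E\chi^2+\widetilde E\widetilde\chi^2)+E\chi+\widetilde E\widetilde\chi .
\]
Combining these facts, for small $a$ we obtain
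\[
\B_r(\phi)\ge\big(\varrho_b(0)\varrho_b(\tfrac\pi2)\big)^{a/2}\big(1-Ca^2(\omega(0)+\omega(\tfrac\pi2))\big)e^{-Ca^3/d^2}\ge D(0,\tfrac\pi2)^{a/2}.
\]
Beckner's theorem now gives $D\le1$. If $D(0,\frac\pi2)\ge1-o(1/d)$ then $\B_r(\phi)=1-o(r-2)$, and Proposition \ref{p:HY} applies. Finally $\phi^\sharp$ is a positive multiple of $(1-\chi^2)^{r'/4}u_0$, so it is within $o(1)$ of $u_0$.
\end{proof}

The Blaschke--Santal\'o inequality states that $|K||K^\circ|\le\pi^2$ for origin-symmetric planar convex bodies, with equality only for ellipses; see \cite{MP}. Let $K$ be the convex hull of the star body of $\varrho$. Its rotation through a right angle lies in $(\sup D)K^\circ$, and so
\begin{equation}\label{bs}
\int\varrho^2\dd\theta\le|K|/\pi\le\sup D .
\end{equation}
This holds for any bounded $\pi$-periodic radial function.

In our case \eqref{big} and $D\le1$ force $|K|\to\pi$ and $|K||K^\circ|\to\pi^2$. By compactness and the equality case, we may apply a symmetry so that $K$ converges to the unit disc. Then $\varrho\le1+o(1)$, and $\int_I\varrho^2\dd\theta\ge\int_I\mathrm d\theta-o(1)$ on each fixed arc $I$.

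Multiply $\varrho$ on $I\cup(I+\pi)$ by a factor $1+o(1/d)$ large enough to make the left side of \eqref{bs} exceed $1$. Since the original $D$ is at most $1$, this produces a pair with $\theta\in I$ and $D(\theta,\theta')\ge1-o(1/d)$. Necessarily $\theta'=\theta+\frac\pi2+o(1)$ modulo $\pi$.

Do this for short arcs about $0$ and $\frac\pi4$. The two hyperbolic geodesics with endpoints $e^{2i\theta},e^{2i\theta'}$ cross within $o(1)$ of the origin. A further symmetry moves the crossing point to the origin and takes the pairs to $(0,\frac\pi2)$ and $(\alpha,\alpha+\frac\pi2)$, with $\frac\pi8\le\alpha\le\frac{3\pi}8$. By Lemma \ref{l:pair}, both $f$ and $u_\alpha$ are within $o(1)$ of $\G_+$.

After a translation, a modulation and an orthogonal change of variables, $f$ is within $o(1)$ of a unit vector $f_1=C\prod_je^{-a_jx_j^2/4}$ with $a_j>0$. At angle $\alpha$ the coefficient $a_j$ becomes
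\[
\frac{a_j\cos\alpha+i\sin\alpha}{\cos\alpha+ia_j\sin\alpha},
\]
whose imaginary and real parts are in the ratio $t_j=\frac12(a_j^{-1}-a_j)\sin2\alpha$. Elements of $\G_+$ have affine phase. So this evolved gaussian is within $o(1)$ of its own modulus times an affine phase.

The inner product of those two unit vectors has modulus at most $\prod_j(1+t_j^2/4)^{-1/4}$. Therefore $\sum_jt_j^2\to0$, and
\[
|\langle f_1,g\rangle|=\prod_j\big(1+\tfrac14(a_j^{1/2}-a_j^{-1/2})^2\big)^{-1/4}\to1 .\qedhere
\]
\end{proof}

\section{Monotonicity near the gaussians}\label{s5}
The second variation at $g$ is computed in \cite{GN,GNO}. What we require is control in a neighbourhood whose size does not depend on $d$ or $p$.

Let $\lambda=(C_{p,q}/G)^2$. For large $p$, Lemma \ref{l:kin} and \eqref{area} give $1\le\lambda\le1+O(\ep)$. Consider a sequence with $d\ge7$ and $p\to\infty$, so that $\ep d\to0$, and unit vectors satisfying $\M(F)^2\ge\lambda-o(\ep)$. By Proposition \ref{p:gl}, we may apply a symmetry and multiply by a scalar so that $g$ is a nearest point of $\G$ and
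\begin{equation}\label{norm}
\begin{gathered}
F=1+R,\qquad R\perp1,x_1,\dots,x_d,|x|^2,\qquad\eta:=\|R\|_2\to0,\\
\delta:=\tfrac2\ep\big(\lambda^{q/2}\|F\|_2^q-M^q\big)\to0,\qquad\text{where }M=\M(F).
\end{gathered}
\end{equation}

\subsection{The sharp inequality}
Let $m(\theta)=(\E V|F_\theta|^q)^{1/q}$, and put
\[
w=(m/M)^p,\qquad c=w^{1-q/p},\qquad\mathrm d\mu=cV\dd\theta\dd\gamma .
\]
Inside $\mu$-integrals we write $h$ for $h_\theta$. Then $\int|F|^q\dd\mu=M^q$, and H\"older's inequality gives $\|h\|_{L^q(\mu)}^2\le\M(h)^2\le\lambda\|h\|_2^2$. Put
\[
\zeta=1-\int c\dd\theta,\qquad H=\int|c-1|\dd\theta .
\]
Since $\int w\dd\theta=1$, $|c-1|\le|w-1|$ and
\begin{equation}\label{young}
\tfrac qp+(1-\tfrac qp)w-c\ge\tfrac qp(\sqrt w-1)^2,
\end{equation}
we have $\zeta\ge\ep dH^2/16$.

Let $\kappa\to0$ and $L\to\infty$ sufficiently slowly, and set
\[
\Omega=\{|R_\theta|>\kappa\}\cup\{|x|^2>d\sqrt p\},\qquad\ell=1_\Omega(L+\log[R_\theta]).
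\]
Then $V\le2$ everywhere and $V=1+o(1)$ off $\Omega$. Also $\E e^\ell\le2$ for each $\theta$, and $\int e^{q(\ell+L1_\Omega)}\dd\mu\le1+o(1)$. By H\"older's inequality there is $\lambda_1=\lambda+o(\ep)$ such that $\int e^{\ep(\ell+L1_\Omega)}|h|^2\dd\mu\le\lambda_1\|h\|_2^2$. Hence
\begin{equation}\label{bad2}
\K(h):=\frac2\ep\Big(\lambda_1\|h\|_2^2-\int e^{\ep\ell}|h|^2\dd\mu\Big)\ge2L\int_\Omega e^{\ep\ell}|h|^2\dd\mu .
\end{equation}

\begin{lemma}\label{l:loc}
Uniformly in $h\in L^2(\gamma)$,
\begin{equation}\label{gap}
\K(h)\ge0.9\langle\min(N,10)h,h\rangle-o(1)\|h\|_2^2 .
\end{equation}
Moreover,
\begin{equation}\label{coer}
(\lambda-1+\zeta)/\ep+dH^2+\K(R)+\eta^2\lesssim\delta .
\end{equation}
\end{lemma}
\begin{proof}
Put $y=|x|^2-d$. Then $V=V_*e^{-\ep y/4}$ with $1-\ep^2d\le V_*\le1$, and $\|y^2\|_2\lesssim d$. Since $R_\theta\perp1,y$, we get $|\E VR_\theta|\lesssim\ep^2d\eta$. The functions $\E VR_\theta$ and $\E VR_\theta^2$ have mean zero in $\theta$, and so
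\[
\Big|\int R\dd\mu\Big|\lesssim H\ep^2d\eta,\qquad\Big|\int R^2\dd\mu\Big|\le2H\eta^2 .
\]
Apply Lemma \ref{l:el}(a) to $M^q=\int|1+R|^q\dd\mu$, absorbing $\vartheta$ into $L$ on $\Omega$. As $\frac12|z|^2+(\Re z)^2=|z|^2+\frac12\Re z^2$,
\[
M^q\le1-\zeta+CH\ep^2d\eta+\lambda_1\eta^2-\tfrac\ep2\K(R)+\ep(1+H+o(1))\eta^2 .
\]
On the other hand $\lambda^{q/2}\|F\|_2^q\ge\lambda(1+\eta^2+\frac\ep2\eta^2)$. Thus
\begin{equation}\label{pre}
\delta\ge\tfrac2\ep(\lambda-1+\zeta)+\K(R)-(1+2H+o(1))\eta^2-o(1)H\eta .
\end{equation}
In particular $\lambda-1+\zeta=o(\ep)$ and $dH^2\to0$. Since $\Pi_0R=\Pi_1R=0$, \eqref{coer} follows from \eqref{pre} and \eqref{gap}.

To prove \eqref{gap}, let $\K_0=\frac2\ep(1-\sum_n\Pi_nV\Pi_n)$. On $L^2(\gamma)$, multiplication by $y$ is the operator $2N+\Delta+\Delta^*$. From $[\Delta,\Delta^*]=4N+2d$ we see that $\|\Delta\Pi_n\|^2\le n(n+d-2)$. So a unit vector $k$ in the range of $\Pi_n$ satisfies
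\[
\E y|k|^2=2n,\qquad\E y^2|k|^2\lesssim(n+1)(n+d).
\]
For $n\ge1$ and $0<s\le\ep/4$ we have $sy\ge-1$, and hence
\[
\E e^{-sy}|k|^2\le1-2sn+Cs^2n(n+d).
\]
Taking $s=\ep/4$ gives $\K_0\ge n(1-C\ep(n+d))$ in degree $n$. If $n\ge c_1/\ep$, with $c_1$ a small constant, take instead $s=c_1/(4n)$ and use $V\le e^{\ep d/4}e^{-sy}$. This gives $\K_0\ge c_1/(2\ep)$ in those degrees. Altogether
\[
\K_0\gtrsim\min(N,1/\ep),\qquad\K_0\ge(1-o(1))\min(N,10).
\]

Given a unit vector $h$, let $k=100(100+\K_0)^{-1}h$, and split $k=k'+k''$ at degree $1/\ep$. Then $\|(N+1)k'\|_2+\ep^{-1}\|k''\|_2\lesssim1$. As $|V-1|\lesssim\min(1,\ep|y|+\ep^2d)$, we have $\|(V-1)k_\theta\|_2\lesssim\ep\sqrt d$. Therefore
\begin{align*}
\int h\bar k\dd\mu-\big\langle(1-\tfrac\ep2\K_0)h,k\big\rangle&=\int(c-1)\langle h_\theta,(V-1)k_\theta\rangle\dd\theta-\zeta\langle h,k\rangle\\
&=O(H\ep\sqrt d+\zeta)=o(\ep).
\end{align*}
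The same holds with $k$ in place of $h$. Lemma \ref{l:el}(b) for $k'$ and $\K(k'')\ge0$ give $\int\min(\ell,\ep^{-1})^2e^{\ep\ell}|k|^2\dd\mu\lesssim1$. So, by \eqref{bad2},
\[
\int\frac{e^{\ep\ell}-1}\ep|hk|\dd\mu\lesssim(\K(h)/L)^{1/2}.
\]
It follows that $\K(h,k)=\langle h,\K_0k\rangle+o(1)(1+\K(h))$ and $\K(k)\le\langle k,\K_0k\rangle+o(1)$. Expanding $\K(h-k)\ge0$ yields
\[
(1+o(1))\K(h)\ge\Big\langle\frac{100\K_0}{100+\K_0}h,h\Big\rangle-o(1),
\]
which implies \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose that $\lambda>1$ along a sequence with $p\to\infty$. Choose unit vectors with $\lambda-\M(F)^2=o(\lambda-1)$. Then $\delta=o((\lambda-1)/\ep)$, contradicting \eqref{coer}. So $\lambda=1$ for all $p$ beyond an absolute constant.

In the same way, \eqref{coer} rules out a sequence of unit vectors outside $\G$ with $p\to\infty$ and $1-\M(F)^q=o(\ep\dist(f,\G)^2)$. Thus $1-\M(F)^q\gtrsim\ep\dist(f,\G)^2$ for large $p$. The theorem follows since $p\ep/q=4/d$ and $G^p\ge1/(2e)$.
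\end{proof}

\subsection{The heat flow}
\begin{proof}[Proof of Theorem \ref{t1}]
We now have $\lambda=1$ and $Q\ge0$. Fix $t>0$, rename $e^{t\Delta}f$ as $f$, and let $u=e^{is\Delta}f$. Integration by parts, as in \cite[Section 3]{BBI}, gives
\[
-Q'/p=G^p\|f\|_2^{p-2}\|\nabla f\|_2^2-\int\|u\|_q^{p-q}\int|u|^\ep\big(|\nabla u|^2+\ep|\nabla|u||^2\big)\dd x\dd s .
\]
Put $\rho=\M(F)/\|F\|_2\le1$, and write the right side as
\[
G^p\|f\|_2^{p-2}\|\nabla f\|_2^2\,(1-\rho^{p-q}J).
\]
H\"older's inequality and Theorem \ref{t2} give $J\le1+\ep$. We claim that, for large $p$,
\begin{equation}\label{J}
J\le1+\tfrac p{10}(1-\rho^q).
\end{equation}
By convexity \eqref{J} implies $J\le\rho^{q-p/2}$, and then $1-\rho^{p-q}J\ge\frac12(1-\rho^p)$. This is the required differential inequality. Strictness then follows from Theorem \ref{t2}, since the heat flow of an $L^2$ function outside $\G$ never enters $\G$.

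Suppose that \eqref{J} fails along a sequence with $p\to\infty$. Then $1-\rho^q\le10\ep/p$, so we may normalise as in \eqref{norm}. This can be done using only translations, modulations, dilations and the maps $e^{is\Delta}$. These conjugate $\nabla$ to a multiple of $\nabla+i\xi$ for some $\xi\in\R^d$, which acts on $F$ as $\mathcal D=\nabla-\frac x2+i\xi$.

For $z\in\mathbb C$ and $h\in\mathbb C^d$ define the real quadratic form
\[
\mathfrak b_z(h)=|1+z|^\ep\Big(|h|^2+\ep\big|\Re\big(\overline{\operatorname{sgn}(1+z)}\,h\big)\big|^2\Big).
\]
In the lens variables $J\|F\|_2^\ep\|\mathcal DF\|_2^2=\int\mathfrak b_R(\mathcal DF)\dd\mu$. To reach a contradiction it is therefore enough to show that
\begin{equation}\label{goal}
\int\mathfrak b_R(\mathcal DF)\dd\mu\le(1+o(p)\ep\delta)\|\mathcal DF\|_2^2 .
\end{equation}

Write $\mathcal DF=a+k$, where $a=-\frac x2+i\xi$ and $k=\mathcal DR$. Let $\alpha^2=\|a\|_2^2=\frac d4+|\xi|^2$. Then $a_\theta=-\frac12e^{-i\theta}x+i\xi$ and $\|\Pi_{\le9}k\|_2\lesssim\alpha\eta$. In particular $\alpha\lesssim\|\mathcal DF\|_2$.

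Let $\ep\,\mathfrak l_z$ be the part of $\mathfrak b_z$ that is real-linear in $z$ at $z=0$. We have the pointwise inequality
\begin{equation}\label{pw}
\mathfrak b_z(a+k)\le\mathfrak b_0(a)+2\mathfrak b_0(a,k)+\ep\,\mathfrak l_z(a)+(1+3\ep)[z]^\ep|k|^2+C\ep|z|^2|a|^2 .
\end{equation}
For $|z|\le\frac12$ this follows from Taylor's theorem and $C|z||a||k|\le|k|^2+C^2|z|^2|a|^2$. For $|z|>\frac12$, first majorise $\mathfrak b_z$ by $(1+\ep)(2[z])^\ep|\cdot|^2$, which differs from $\mathfrak b_0$ by $O(\ep|z|)$, and argue in the same way.

We integrate the terms of \eqref{pw} against $\mu$, using \eqref{coer} throughout. Two of them need the bound
\begin{equation}\label{Gam}
\Gamma:=\int c\,\E\,1_\Omega|R_\theta|^2\dd\theta=o(\delta).
\end{equation}
To see this, note that $\int e^{\ep\ell}|R|^2\dd\mu=\lambda_1\eta^2-\frac\ep2\K(R)=\eta^2+o(\delta)$. The part of this integral over $\Omega$ is $o(\delta)$ by \eqref{bad2}, and the rest equals $(1+o(1))((1-\zeta)\eta^2-\Gamma)$.

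\emph{The fourth term.} By \eqref{gap}, applied to each component of $k$,
\[
(1+3\ep)\int[R]^\ep|k|^2\dd\mu\le(1-\ep)\|k\|_2^2+C\ep\delta\alpha^2 .
\]

\emph{The fifth term.} We have $|x|^2V\lesssim d\sqrt p$ off $\Omega$, and $|x|^2V\lesssim1/\ep\lesssim pd$ everywhere. So \eqref{Gam} gives $\int|R|^2|a|^2\dd\mu=o(p)\delta\alpha^2$.

\emph{The third term.} The quadratic expressions in $a_\theta$ which occur have $\theta$-frequencies at most $2$ in modulus, and the coefficients at frequency $\pm2$ are multiples of $|x|^2$. On the other hand $R$ has no components of degree $0$ or $1$, and $\Pi_2R$ is a harmonic quadratic form. Hence $\E V\mathfrak l_{R_\theta}(a_\theta)$ has mean zero in $\theta$, and $|\int\mathfrak l_R(a)\dd\mu|\lesssim H\eta\alpha^2\lesssim\delta\alpha^2$.

\emph{The second term.} Orthogonality in $\theta$ shows that $\int\E V\mathfrak b_0(a_\theta,k_\theta)\dd\theta=\Re\langle a,k\rangle$. Since $\|V-1\|_4\lesssim\ep\sqrt d$, the integrand differs from $\Re\langle a,k\rangle$ by $O(\ep\sqrt d\,\alpha\|k\|_2)$. Inserting the weight $c$ therefore changes the integral by
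\[
O\big((\zeta+H\ep\sqrt d)\alpha\|k\|_2\big)=O\big(\ep\sqrt\delta\,\alpha\|k\|_2\big).
\]

\emph{The first term.} Here $\E V\mathfrak b_0(a_\theta)=\alpha^2+\frac{\ep d}{4q}\cos2\theta$. We claim that $\int c\cos2\theta\dd\theta=o(p)\delta$.

The left side of \eqref{young} is nonnegative and has integral $\zeta$. It equals $(1-\frac qp)(w-c)-\frac qp(c-1)$, and $w-c=cM^{-q}(m^q-M^q)$. Thus
\[
\frac1p\Big|\int c\cos2\theta\dd\theta\Big|\lesssim\zeta+\Big|\int c\,(m^q-M^q)\cos2\theta\dd\theta\Big| .
\]
We have $M^q=1+\eta^2+o(\delta)$. By Lemma \ref{l:el}(a), \eqref{bad2} and \eqref{Gam},
\[
\int c\,\big|m^q-1-\eta^2-q\Re\E VR_\theta\big|\dd\theta=o(\delta).
\]
Finally $\E V\Pi_2R=0$, so $|\int c\,\E VR_\theta\cos2\theta\dd\theta|\lesssim H\ep^2d\eta=o(\delta)$. This proves the claim.

Adding the five contributions,
\[
\int\mathfrak b_R(\mathcal DF)\dd\mu\le\|\mathcal DF\|_2^2-\ep\|k\|_2^2+C\ep\sqrt\delta\,\alpha\|k\|_2+o(p)\ep\delta\alpha^2 .
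\]
Completing the square in $\|k\|_2$ gives \eqref{goal}.
\end{proof}

\section{Remarks on complete monotonicity}\label{s6}
It remains to show that the arithmetic restriction in \cite{BBI} is necessary for complete monotonicity. We use Bernstein's theorem, that a completely monotone function is the Laplace transform of a positive measure.

\begin{proof}[Proof of Theorem \ref{t3}]
Sufficiency is \cite[Corollary 2]{BBI}. Conversely, suppose that the quantity in question, now denoted by $Q$, is always completely monotone. Clearly $A>0$.

First take $f=g+e^{1+i\Lambda x_1}g$ and $t=\tau/\Lambda^2$, and let $\Lambda\to\infty$. The two waves separate at each time $s\ne0$, so $Q(t)$ converges to
\[
A(1+e^{2(1-\tau)})^{p/2}-G^p(1+e^{q(1-\tau)})^{p/q}.
\]
This limit is completely monotone, so it extends holomorphically to $\Re\tau>0$. Continuing it vertically from $\tau=1$, first to $1+i\pi/q$ and then to $1+i\pi/2$, we see that $j=p/q$ and $p/2$ are integers. Since $p/2-p/q=2/d$, we have $d\le2$ and $q=2+4/(dj)$. So either $(p,q,d)$ is one of the three triples, or $2<q<4$.

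Suppose that $2<q<4$. Let $\phi=x_1g$, which is entire, and let $e_1$ be the first coordinate vector. Take $f(x)=e^{i\Lambda x_1}\phi(x-ie_1)$ and $t=(1+\sigma)/(2\Lambda)$. As $\Lambda\to\infty$, $e^{pt\Lambda^2}Q(t)$ converges locally uniformly in $\sigma>-1$ to the deficit of
\[
\phi(x+i\sigma e_1)=e^{\sigma^2/4-i\sigma x_1/2}(x_1+i\sigma)g .
\]
Each function in this sequence is a two-sided Laplace transform of a positive measure, so it is bounded on vertical strips by its real values. By Montel's theorem the limit is analytic. Hence
\[
I(\sigma)=\int\big(\E V|x_1+i\sigma e^{i\theta}|^q\big)^j\dd\theta
\]
is analytic at $\sigma=0$.

The inner expectation equals $\int(x^2+b^2)^{q/2}\varphi(x-a)\dd x$, where $\varphi$ is a fixed gaussian density on $\R$, $a=-\sigma\sin\theta$ and $b=\sigma\cos\theta$. Expand $(x^2+b^2)^{q/2}$ in powers of $b^2$, keeping two terms if $q\le3$ and three terms if $q>3$. The retained terms integrate to smooth functions of $(a,b)$. The remainder has one sign, and its integral is comparable in size to $|b|^{q+1}$, or to $b^4\log(1/|b|)$ when $q=3$.

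So $I$ differs from a smooth function by a term of exact order $|\sigma|^{q+1}$ with $q+1\notin\mathbb N$, or of exact order $\sigma^4\log(1/|\sigma|)$. This is impossible for an analytic function.
\end{proof}

It is natural to ask whether Theorem \ref{t1} holds whenever $p\ge q$, which would include the conjecture of \cite{HZ}. Our argument uses the size of $p$ essentially, both to reach the hypothesis of Proposition \ref{p:HY} and in Section \ref{s5}, and it leaves this question open.

\end{document}
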